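# Sharp contraction rates for Bayesian nonparametric regression using location-scale kernel mixtures with application to density estimation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bayesian kernel mixtures are known to attain adaptive minimax rates when all kernels share one bandwidth. In the usual Dirichlet process mixture of normals, however, each kernel draws its own covariance matrix from a fixed base measure, and the available upper bounds are slower. We show that the loss is real and determine its size. Suppose that the base measure gives probability about $\exp(-s^{-\kappa})$ to bandwidths below $s$. Then, over $\alpha$-Hölder regression functions or densities of $d$ variables, the posterior contracts at the rate $n^{-\alpha/(2\alpha+d+\kappa)}$ and no faster, up to logarithmic factors. The normal-inverse-Wishart base measure has $\kappa=2$. The standard model and its posterior mean are therefore polynomially suboptimal for every smoothness level and every dimension. Base measures with $\kappa=0$, such as the log-normal, adapt at the minimax rate up to logarithms. They do so even over spatially inhomogeneous Besov classes, on which we show that a common bandwidth is polynomially suboptimal for density estimation.

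## 1 Introduction

Consider independent observations $y_i=f_0(x_i)+e_i$, $i=1,\dots,n$, with covariates $x_i\in\mathbb R^d$ and normal errors $e_i$. If $f_0$ has smoothness $\alpha$, the best possible rate of estimation in $L_2$ is $n^{-\alpha/(2\alpha+d)}$ (Stone, 1982). A basic test of a prior is whether its posterior contracts at this rate without being told $\alpha$.

Kernel mixtures with a common bandwidth pass this test up to logarithms. For densities, this follows from the work of Ghosal and van der Vaart (2007), Kruijer et al. (2010) and Shen et al. (2013). For regression and conditional densities, see de Jonge and van Zanten (2010) and Norets and Pati (2017). Xie and Xu (2017) prove it for local polynomials averaged with normalized kernel weights, again with one bandwidth. They also report poor coverage near a bump of the regression function, and suggest over-smoothing as the cause.

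The natural response is to give each kernel its own bandwidth, as the classical models do. In the Dirichlet process mixtures of Escobar and West (1995) and Müller et al. (1996), every normal component has its own covariance matrix. The regression function is then a kernel mixture of linear polynomials with kernel-specific bandwidths. Tokdar (2006) and Canale and De Blasi (2017) proved posterior consistency for such location-scale mixtures. The rates in the latter paper are polynomially slower than the minimax rate. Naulet and Rousseau (2017) met the same difficulty in regression with signed mixtures. They noted that, without lower bounds, one cannot decide whether location-scale mixtures are better or worse than location mixtures. To our knowledge, this question has remained open.

We answer it for Dirichlet process mixtures of normals. The answer depends on one number, the index $\kappa$ of the base measure at small bandwidths. The table gives the exponent $\gamma$ in the worst-case rate $n^{-\gamma}$. Here $\alpha'=\alpha-d/r+d/2<\alpha$, and the first row concerns density estimation.

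| Bandwidths | $\alpha$-Hölder class | Besov class $B^\alpha_{r,\infty}$, $r<2$, $\alpha>d/r$ |
|---|---|---|
| Common | $\alpha/(2\alpha+d)$ (known) | at most $\alpha'/(2\alpha'+d)$ |
| Kernel-specific, $\kappa>0$ | $\alpha/(2\alpha+d+\kappa)$ | at most $\alpha/(2\alpha+d+\kappa)$ |
| Kernel-specific, $\kappa=0$ | $\alpha/(2\alpha+d)$ | $\alpha/(2\alpha+d)$ |

The conjugate base measure has $\kappa=2$, so it behaves as if there were two additional covariates. For a twice differentiable function of one variable, the rate is $n^{-2/7}$ instead of $n^{-2/5}$. Changing the base measure removes the loss and gives spatial adaptation as well.

The new results are the lower bounds and the adaptation over Besov classes. The upper bound for $\kappa>0$ charges each narrow kernel for its prior probability, as Canale and De Blasi (2017) and Naulet and Rousseau (2017) do. Deriving lower bounds from a comparison of prior masses goes back to Castillo (2008). Our contribution there is a bound on the effective dimension of the posterior.

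The Besov result combines the adaptive partitions of Birman and Solomjak (1967) with a new construction of *positive* mixtures. For signed mixtures, approximation with varying scales is due to Hangelbroek and Ron (2010). Related phenomena are known for series priors: heavy tails help adaptation (Agapiou and Castillo, 2024), and Gaussian priors fail on inhomogeneous classes (Agapiou and Wang, 2024).

Section 2 describes the model and the prior. Section 3 gives the results for regression, and Section 4 applies the same arguments to density estimation. Section 5 is a discussion. Notation is collected in the Appendix, and all proofs are in the Supplementary Material that follows it.

## 2 Preliminaries

### 2.1 Setup

The data $\mathcal D_n$ are $n$ independent observations of $z=(x,y)\in\mathbb R^{d+1}$ with density

$$p_0(x,y)=p_x(x)\,\phi(y-f_0(x)),\qquad p_x=\phi\,e^{u_0}.$$

Here $\phi$ is the standard normal density in the appropriate dimension. Both $f_0$ and $u_0$ are unknown. We write $\ell=\log n$ and $\mathcal X=[0,1]^d$.

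Let $\mathfrak C^{\alpha,B}$ be the ball of radius $B$ in the $\alpha$-Hölder space on $\mathbb R^d$. To allow smoothness that varies in space, we use a larger scale of classes. For a dyadic cube $Q$, let $3Q$ be the concentric cube with three times the side, and put

$$e(v,Q)=\min_{\deg \tilde v\le\lfloor\alpha\rfloor}\ \sup_{3Q}|v-\tilde v|,$$

where $\tilde v$ ranges over polynomials. Let $1\le r\le\infty$ and $\alpha>d/r$. The class $\mathfrak B_r^{\alpha,B}$ consists of the functions with $\|v\|_\infty\le B$ and

$$\Big(2^{-id}\sum_{Q\subset U,\ \mathrm{side}(Q)=2^{-i}}e(v,Q)^r\Big)^{1/r}\le B2^{-i\alpha}\tag{1}$$

for all $i\ge0$ and all dyadic unit cubes $U$. For $r=\infty$ the left side is a maximum.

This class contains a ball of the Besov space $B^\alpha_{r,\infty}(\mathbb R^d)$ (Triebel, 1992, Section 3.5), although we use only (1). Taylor's theorem gives $\mathfrak C^{\alpha,B}\subset\mathfrak B_r^{\alpha,CB}$. We write $\mathcal P_r^{\alpha,B}$ for the set of densities $p_0$ with $u_0,f_0\in\mathfrak B_r^{\alpha,B}$.

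The joint density is modeled as a mixture of normals,

$$p_P(z)=\sum_{k=1}^\infty\pi_k\,\mathrm N(z\mid\mu_k,\Sigma_k),\qquad P=\sum_{k=1}^\infty\pi_k\delta_{(\mu_k,\Sigma_k)}.$$

The conditional mean of $y$ then has the form

$$\sum_k w_k(x)(a_k+b_k^{\mathrm T}x),\qquad w_k(x)=\frac{\pi_k\mathrm N(x\mid\mu_k^x,\Sigma_k^{xx})}{\sum_l\pi_l\mathrm N(x\mid\mu_l^x,\Sigma_l^{xx})}.$$

A component with a tiny weight and a huge mean can change this function without visibly changing $p_P$. We therefore define the regression function on the range $|y|\le\ell$, which contains all responses with probability tending to one:

$$f_P=\frac{N_P}{D_P},\qquad D_P(x)=\int_{-\ell}^{\ell}p_P(x,y)\,dy,\qquad N_P(x)=\int_{-\ell}^{\ell}y\,p_P(x,y)\,dy .$$

Its posterior mean is $\hat f_n=\int f_P\,d\Pi(P\mid\mathcal D_n)$.

### 2.2 Prior specification

The prior $\Pi$ is the Dirichlet process with mass $M>0$ and base measure $G$. Thus $\pi_k=V_k\prod_{l<k}(1-V_l)$ with independent $V_k\sim\mathrm{Beta}(1,M)$, and the atoms $(\mu_k,\Sigma_k)$ are independent draws from $G$ (Sethuraman, 1994).

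We say that $G$ has **index** $\kappa\ge0$ if the following hold for some $a,A>0$ and all $0<s\le1$.

- **(G1)** $\int(|\mu|+\|\Sigma\|+\|\Sigma^{-1}\|)^a\,dG<\infty$.
- **(G2)** $G$ has a Lebesgue density that is at least $\exp\{-As^{-\kappa}(\log(e/s)+|\mu|)^A\}$ whenever $s^2I\preceq\Sigma\preceq2I$.
- **(G3)** If $\kappa>0$, then $G(\lambda_{\min}(\Sigma)\le s^2)\le A\exp(-s^{-\kappa}/A)$.

**Remark 1.** Let $\Sigma$ be inverse-Wishart. Let $\mu$ be normal, either independent of $\Sigma$ or with covariance proportional to $\Sigma$. Then $\kappa=2$. Condition (G2) can be read off the density, and (G3) holds because $\operatorname{tr}\Sigma^{-1}$ has an exponential tail.

**Remark 2.** Let $\mu$ be normal and independent of $\Sigma=\exp(S)$, where $S$ is a nondegenerate symmetric Gaussian matrix (Leonard and Hsu, 1992). Then $\kappa=0$. Indeed, the density of $\Sigma$ is at least $\exp\{-C\log^2(e/s)\}$ on the set in (G2).

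## 3 Convergence properties of the kernel mixture regression

Throughout, put

$$\epsilon_n=n^{-\alpha/(2\alpha+d+\kappa)} .$$

The prior depends on none of $n,\alpha,r,B$.

**Theorem 1 (Rate of contraction).** *Let $G$ have index $\kappa$, and let $\alpha>d/r$. Suppose that $r=\infty$ or $\kappa=0$. Then, for some $t>0$,*

$$\sup_{p_0\in\mathcal P_r^{\alpha,B}}\mathbb E_0\,\Pi\Big(H(p_P,p_0)+\|f_P-f_0\|_{L_2(\mathbb P_x)}>\epsilon_n(\log n)^t\ \Big|\ \mathcal D_n\Big)\to0 .$$

For $\kappa=0$, this is the minimax rate up to a logarithmic factor, simultaneously over all the classes. For $\kappa>0$, the next theorem shows that the slower rate cannot be improved.

**Theorem 2 (Lower bound).** *Let $G$ have index $\kappa>0$, let $\alpha,B>0$, and let the covariates be standard normal. There is $t>0$ such that the following hold.*

*(i) For some fixed $f_0\in\mathfrak C^{\alpha,B}$,*

$$\Pi\Big(\|f_P-f_0\|_{L_2(\mathbb P_x)}\le\epsilon_n(\log n)^{-t}\ \Big|\ \mathcal D_n\Big)\to0\quad\text{in }\mathbb P_0\text{-probability}.$$

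*(ii) For some sequence of true functions $f_{0,n}\in\mathfrak C^{\alpha,B}$,*

$$\mathbb P_0\Big(\|\hat f_n-f_{0,n}\|_{L_2(\mathbb P_x)}\le\epsilon_n(\log n)^{-t}\Big)\to0 .$$

The function in (i) is not exceptional: almost every realization of a series with random signs has this property. The same lower bound holds for $H(p_P,p_0)$, with a larger $t$, by inequality (S2) below.

We now outline the proofs. Theorem 1 follows the prior mass and testing method of Ghosal et al. (2000). It needs a positive mixture that uses narrow kernels only where the truth is rough.

**Lemma 1 (Approximation).** *Let $p_0\in\mathcal P_r^{\alpha,B}$, $\alpha>d/r$ and $n^{-1}\le\epsilon\le\ell^{-2}$. For large $n$, there are a probability density $\bar p$ and a mixture $q$ of $K\le\ell^C\epsilon^{-d/\alpha}$ normal densities such that*

$$\sup|\log(\bar p/p_0)|\le C\ell\epsilon,\qquad \|q-\bar p\|_1\le n^{-4}.$$

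*The $k$th component of $q$ has mean $|\mu_k|\le C\ell$ and covariance $\frac12\operatorname{diag}(\sigma_k^2I_d,1)$, with $n^{-C}\le\sigma_k\le1$. If $r=\infty$, then $\sigma_k\ge\ell^{-C}\epsilon^{1/\alpha}$.*

The construction repeatedly splits a normal density into narrower ones. It stops once the truth is close to a polynomial near the current center. Optional stopping keeps the decomposition exact and its weights positive.

For Theorem 2, the key fact is that the posterior uses far fewer parameters than the data could support.

**Proposition 1 (Effective dimension).** *Let $G$ satisfy (G3) with $\kappa>0$. Let the weights $(\pi_k)$ have any distribution independent of the atoms. Put $\omega=n^{1/(2\alpha+d+\kappa)}$ and fix $c\ge1$. For large $n$, there is a set $\Omega_n$ with*

$$\Pi(\Omega_n^c)\le\exp(-\omega^{d+\kappa}\ell^{\,c})$$

*such that $\{(D_P,N_P):P\in\Omega_n\}$ has an $n^{-5}$-net in $L_1(\mathcal X)\times L_1(\mathcal X)$ with at most $\exp(\omega^d\ell^C)$ elements.*

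Note that $n\epsilon_n^2=\omega^{d+\kappa}$. Up to logarithms, this is the largest loss in log prior probability that the likelihood can repay. A kernel narrower than $1/\omega$ costs $\omega^\kappa$, so only about $\omega^d$ such kernels can occur. The wider kernels together also have about $\omega^d$ degrees of freedom on $\mathcal X$. A set of this dimension cannot approximate a typical $\alpha$-Hölder function to better than $\omega^{-\alpha}=\epsilon_n$.

## 4 Application to density estimation

### 4.1 Setup and prior specification

Now only $x_1,\dots,x_n$ are observed, with density $p_0=\phi e^{u_0}$. The prior is that of Section 2.2 on $\mathbb R^d$. The posterior mean $\hat p_n$ is the predictive density. Lemma 1 and Proposition 1 hold with the response deleted, in which case $D_P=p_P$ and $N_P=0$.

For comparison, let $\Pi^{\mathrm{com}}$ be the prior with a common bandwidth, under which $p_P=\sum_k\pi_k\mathrm N(\cdot\mid\mu_k,\sigma^2I)$. Its weights are as before. The $\mu_k$ are i.i.d. with a positive continuous density, and $\sigma$ is independent with a positive continuous density on $(0,\infty)$.

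### 4.2 Convergence results

**Theorem 3.** *Let $G$ have index $\kappa$. There is $t>0$ such that the following hold.*

*(i) If $\alpha>d/r$, and $r=\infty$ or $\kappa=0$, then*

$$\mathbb E_0\Pi\big(H(p_P,p_0)>\epsilon_n\ell^t\mid\mathcal D_n\big)\to0$$

*uniformly over $u_0\in\mathfrak B_r^{\alpha,B}$.*

*(ii) If $\kappa>0$, then for some fixed $u_0\in\mathfrak C^{\alpha,B}$,*

$$\Pi\big(\|p_P-p_0\|_1\le\epsilon_n\ell^{-t}\mid\mathcal D_n\big)\to0\quad\text{in probability}.\tag{2}$$

*For some sequence $u_{0,n}\in\mathfrak C^{\alpha,B}$, also $\mathbb P_0(\|\hat p_n-p_{0,n}\|_1\le\epsilon_n\ell^{-t})\to0$.*

*(iii) Let $\kappa>0$. Replace the Dirichlet weights by any weights, independent of the atoms, such that $\Pi(\pi_1>1-s)\ge s^C$ for small $s$. Then (2) holds along some sequence $u_{0,n}\in\mathfrak C^{\alpha,B}$.*

Part (iii) covers Pitman–Yor processes and mixtures of finite mixtures that allow a single component. The loss is thus caused by the base measure, and these choices of weights do not repair it.

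Returning to a common bandwidth repairs it only for spatially homogeneous densities.

**Theorem 4 (Common bandwidth).** *Let $1\le r<2$, $\alpha>d/r$ and $\alpha'=\alpha-d/r+d/2$. There are $c>0$ and a sequence $u_{0,n}\in\mathfrak B_r^{\alpha,B}$ such that*

$$\Pi^{\mathrm{com}}\Big(H(p_P,p_{0,n})\le c\,(n\ell^{2d+1})^{-\alpha'/(2\alpha'+d)}\ \Big|\ \mathcal D_n\Big)\to0\quad\text{in probability}.$$

This exponent is the one that limits linear estimators (Donoho et al., 1996). It is strictly smaller than the exponent that Theorem 3(i) gives for $\kappa=0$.

## 5 Discussion

Kernel-specific bandwidths improve on a common bandwidth when the base measure has index zero. With an inverse-Wishart base measure they do worse on Hölder classes. The loss also matters when the mixture estimates a nuisance function. Semiparametric arguments commonly need a rate faster than $n^{-1/4}$, which corresponds to the condition $\alpha>d/2$ in the partial linear model of Xie and Xu (2017). With $\kappa=2$, such a rate holds uniformly over the Hölder class only when $\alpha>d/2+1$.

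Several questions remain. Our upper and lower bounds differ by powers of $\log n$. The upper bounds assume that the covariate density is comparable to a normal density. The regression results concern the conditional mean on $|y|\le\log n$, and the unrestricted mean would need further control of distant components. Finally, the base measure is fixed. A hyperprior on its scale, as in Richardson and Green (1997), makes the atoms dependent and lets them share the cost of being narrow. Our lower bounds do not apply to that prior.

## Appendix: Notations

We write $|\cdot|$ for the maximum norm of a vector, $\|\Sigma\|$ for the operator norm, and $\phi_\sigma$ for the $\mathrm N(0,\sigma^2I)$ density. The covariate distribution is $\mathbb P_x$. The Hellinger distance is $H(p,q)=\|\sqrt p-\sqrt q\|_2$, and $\chi^2(p,q)=\int p^2/q-1$.

Constants $c,C>0$ may change from line to line. They may depend on $d,\alpha,r,B$ and the prior, but not on $n$ or on the member of the class. The symbol $\lesssim$ hides such a constant. The sample size is always large. A quantity is *negligible* if it is $O(n^{-b})$ for every $b$.

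## Supplementary Material

The proofs are written for regression. For density estimation, delete the coordinate $y$ and the function $f_0$. The few other differences are stated where they occur.

### S1 Two preliminary bounds

Under the Dirichlet process, $-\log\sum_{k>K}\pi_k$ is a sum of $K$ independent exponential variables with rate $M$. The Poisson tail bound gives, for $K\ge\ell^2$,

$$\Pi\Big(\sum_{k>K}\pi_k>n^{-2}\Big)\le(2eM\ell/K)^K\le e^{-K}.\tag{S1}$$

**Lemma S1.** *Let $\ell^2\le n\delta^2\le n$. Suppose that some density $\bar p$ satisfies*

$$\chi^2(p_0,\bar p)\le\delta^2,\qquad \Pi(\|p_P-\bar p\|_1\le2n^{-4})\ge e^{-n\delta^2}.$$

*(a) Let $\Pi$ be any prior, $\mathcal A$ a set and $T_n\in\{0,1\}$ a test with $\int_{\mathcal A}\mathbb E_P(1-T_n)\,d\Pi\le e^{-5n\delta^2}$. Then $\Pi(\mathcal A\mid\mathcal D_n)\le e^{-n\delta^2}$ with probability at least $1-\mathbb E_0T_n-o(1)$. In particular, this applies with $T_n=0$ if $\Pi(\mathcal A)\le e^{-5n\delta^2}$.*

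*(b) For the Dirichlet process with (G1), $\Pi(H(p_P,p_0)>\ell\delta\mid\mathcal D_n)\le e^{-n\delta^2}$ with probability $1-o(1)$.*

*The $o(1)$ terms are uniform in $p_0$.*

*Proof.* (a) For $\|p-\bar p\|_1\le2n^{-4}$, let $S_p=\{p<(1-1/n)\bar p\}$. Then $\int_{S_p}\bar p\le2n^{-3}$, and the Cauchy–Schwarz inequality gives $\mathbb P_0(S_p)\le2n^{-3/2}$. Apply Fubini's theorem and Markov's inequality. With probability at least $1-4n^{-1/2}$, half the prior mass of this neighborhood consists of densities $p$ for which no observation lies in $S_p$. For those densities, $\prod_ip(z_i)\ge\frac14\prod_i\bar p(z_i)$. Also,

$$\mathbb P_0\Big(\prod_i\frac{p_0}{\bar p}(z_i)>e^{2n\delta^2}\Big)\le(1+\delta^2)^ne^{-2n\delta^2}\le e^{-n\delta^2}.$$

Hence $\int\prod_i(p_P/p_0)(z_i)\,d\Pi\ge e^{-3n\delta^2}/8$ with probability $1-o(1)$. The same integral over $\mathcal A$, multiplied by $1-T_n$, has expectation at most $e^{-5n\delta^2}$. Markov's inequality proves (a).

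(b) Put $K=\lceil6n\delta^2\rceil$ and

$$L_k=\big\lceil\log(2+|\mu_k|+\|\Sigma_k\|+\|\Sigma_k^{-1}\|)\big\rceil .$$

By (G1), the $L_k$ have an exponential moment. By Chernoff's bound and (S1), for large $C_1$ the set

$$\mathcal M_n=\Big\{\sum_{k>K}\pi_k\le n^{-2},\ \ \sum_{k\le K}L_k\le C_1K\Big\}$$

has prior probability at least $1-2e^{-K}$.

There are at most $e^{CK}$ possible sequences $(L_k)_{k\le K}$. Normal densities with a given value of $L_k$ have an $n^{-2}$-net in $L_1$ of size $(ne^{L_k})^C$, obtained by rounding their parameters. The first $K$ weights have an $n^{-2}$-net in $\ell_1$ of size $n^{CK}$. Since $H^2\le\|\cdot\|_1$, the set $\mathcal M_n$ is covered by $e^{CK\ell}$ Hellinger balls of radius $\delta$.

We use the tests of Le Cam and Birgé (Ghosal and van der Vaart, 2017, Appendix D). If $H(p_1,p_0)\ge\eta$, there is a test of $p_0$ against the ball $H(p,p_1)\le\eta/2$ with both errors at most $e^{-cn\eta^2}$. Take the maximum of these tests, with $\eta=\ell\delta/2$, over the centers at distance at least $\eta$ from $p_0$. Its first error is at most $\exp(CK\ell-cn\ell^2\delta^2)\to0$. Its second error on $\mathcal M_n\cap\{H>\ell\delta\}$ is at most $\exp(-cn\ell^2\delta^2)$. Part (a) applies. ∎

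The second bound transfers Hellinger distance to the regression function. Let $D_0,N_0$ be defined from $p_0$ as in Section 2.1, and put $H_x^2=\int(\sqrt{p_P}-\sqrt{p_0})^2\,dy$.

The inequality $\big\|g/\|g\|-g_0/\|g_0\|\big\|\le2\|g-g_0\|/\|g_0\|$ in $L_2[-\ell,\ell]$ shows that the two conditional densities on $[-\ell,\ell]$ are within Hellinger distance $2H_x/\sqrt{D_0(x)}$. Therefore $|f_P-N_0/D_0|\le4\ell H_x/\sqrt{D_0}$. Moreover, $D_0\ge p_x/2$, and $N_0/D_0-f_0$ is uniformly negligible. Hence

$$\|f_P-f_0\|_{L_2(\mathbb P_x)}\lesssim\ell H(p_P,p_0)+n^{-4}.\tag{S2}$$

### S2 Proof of Lemma 1

**Step 1: a stopped decomposition.** Put $\sigma_j=2^{-j}$. Let $W_0=0$, and let $W_j\in\mathbb R^d$ have independent increments $W_{j+1}-W_j\sim\mathrm N(0,(\sigma_j^2-\sigma_{j+1}^2)I)$. For each $x$, the sequence $\phi_{\sigma_j}(x-W_j)$ is a martingale.

Call a dyadic cube *good* if $e(u_0,Q)\le\epsilon$ and $e(f_0,Q)\le\epsilon$, and *bad* otherwise. Choose $j_0$ so that $T=2^{j_0}\in[\ell^3,2\ell^3)$. Let $\tau$ be the first $j\ge j_0$ for which the dyadic cube of side $T\sigma_j$ containing $W_j$ is good.

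By (1), every cube of side $2^{-i}$ is good once $B2^{-i(\alpha-d/r)}\le\epsilon$. Thus $\tau\le C\ell$, and $\sigma_\tau\gtrsim\epsilon^{1/\alpha}/T$ if $r=\infty$. Optional stopping gives

$$\phi(x)=\mathbb E\,\phi_{\sigma_\tau}(x-W_\tau).$$

Let $\tilde u,\tilde f$ be best polynomial approximations to $u_0,f_0$ on $3Q$, where $Q$ is the good cube at time $\tau$. Let $E$ be the event that $|W_{j+1}-W_j|\le\ell\sigma_j$ for all $j<\tau$. Its complement has negligible probability, and $|W_j|\le2\ell$ for $j\le\tau$ on $E$. Put

$$J(x,y)=\mathbf 1_E\,\mathbf 1\{|x-W_\tau|\le\ell\sigma_\tau,\ |y-\tilde f(W_\tau)|\le\ell\}\,\phi_{\sigma_\tau}(x-W_\tau),$$

$$p_0'=\mathbb E[J]\,e^{u_0(x)}\phi(y-f_0(x)),\qquad \tilde p=\mathbb E\big[J\,e^{\tilde u(x)}\phi(y-\tilde f(x))\big].$$

Then $p_0'\le p_0$. By normal tail bounds and the boundedness of $u_0$ and $f_0$, the integral $\int(p_0-p_0')$ is negligible. Wherever $J>0$, we have $x\in3Q$ and $|y|\le\ell+B+1$. It follows that $\tilde p=p_0'e^{O(\ell\epsilon)}$ pointwise.

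Define $\bar p$ by normalizing $\tilde p+p_0-p_0'$. Then $|\log(\bar p/p_0)|\le C\ell\epsilon$ everywhere. It remains to approximate $\tilde p$ by a finite positive mixture, with negligible $L_1$ error.

**Step 2: positive deconvolution.** Fix an outcome in $E$, and use the coordinates

$$\zeta=\big((x-W_\tau)/\sigma_\tau,\ y-\tilde f(W_\tau)\big).$$

As a density in $\zeta$, the integrand defining $\tilde p$ equals $e^{\tilde u(W_\tau)}\phi(\zeta)F(\zeta)\mathbf 1\{|\zeta|\le\ell\}$, where

$$F=\exp\big\{\Delta\tilde u+\zeta_y\,\Delta\tilde f-(\Delta\tilde f)^2/2\big\}.$$

Here $\Delta\tilde u=\tilde u(x)-\tilde u(W_\tau)$, and $\Delta\tilde f$ is defined likewise.

Both polynomials have bounded degree and are bounded by $B+1$ on the real cube $|x-W_\tau|\le T\sigma_\tau$. Thus $\Delta\tilde u$ and $\Delta\tilde f$ are $O(\ell/T)=O(\ell^{-2})$ on the complex polydisc $|\zeta|\le4\ell$. The function $F$ is entire, real at real arguments, and satisfies $|F-1|\le1/2$ on this polydisc.

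Let $\xi,\xi'$ be independent standard normal vectors. For real $|\zeta|\le2\ell$, put

$$R(\zeta)=\mathbb E\big[F(\zeta+\mathrm i\xi)\,\mathbf 1\{|\xi|\le\ell\}\big].$$

By the symmetry of $\xi$, the function $R$ is real, and so $0\le R\le3/2$. Define the positive measure

$$\nu(d\mu)=R(2\mu)\,\mathbf 1\{|\mu|\le\ell\}\,\phi_{1/\sqrt2}(\mu)\,d\mu .$$

Completing the square gives

$$(\phi_{1/\sqrt2}*\nu)(\zeta)=\phi(\zeta)\,\mathbb E\big[F(\zeta+\xi'+\mathrm i\xi)\,\mathbf 1\{|\xi|\le\ell,\ |\zeta+\xi'|\le2\ell\}\big].$$

For $|\zeta|\le\ell$, the event in the indicator contains $\{\max_k|\xi'_k+\mathrm i\xi_k|\le\ell\}$, whose complement has negligible probability. Conditionally on this smaller event, the complex coordinates are independent and rotation invariant. By the mean value property, the conditional expectation of $F(\zeta+\xi'+\mathrm i\xi)$ is $F(\zeta)$. For $|\zeta|>\ell$, the convolution is at most $\frac32\phi(\zeta)$. Hence

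$$\big\|\phi F\mathbf 1\{|\zeta|\le\ell\}-\phi_{1/\sqrt2}*\nu\big\|_1\quad\text{is negligible.}$$

Return to the original coordinates and average over the walk. Up to a negligible $L_1$ error, $\tilde p$ equals $\sum_j\mathrm N(0,\Gamma_j)*\nu_j$. Here $\Gamma_j=\frac12\operatorname{diag}(\sigma_j^2I_d,1)$, and the $\nu_j$ are positive measures of bounded total mass.

**Step 3: counting kernels.** All the $\nu_j$ are supported in $|\mu|\le C\ell$. For $j>j_0$, the $x$-coordinates of the support of $\nu_j$ lie within $3\ell\sigma_j$ of a bad cube of side $2T\sigma_j$ that meets $[-2\ell,2\ell]^d$. By (1), the number of such bad cubes of side $2^{-i}$ is at most

$$C\ell^d\,2^{id}\min\{1,(B2^{-i\alpha}/\epsilon)^r\}.$$

For $r=\infty$, this number is zero once $B2^{-i\alpha}\le\epsilon$. Since $\alpha r>d$, the sum over $i$ is at most $C\ell^d\epsilon^{-d/\alpha}$.

Cover the support of $\nu_j$ by disjoint boxes with side $\sigma_j$ in each $x$-coordinate and side $1$ in $y$. Including the level $j_0$, at most $\ell^C\epsilon^{-d/\alpha}$ boxes are needed in total.

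On each box we match moments, as in Ghosal and van der Vaart (2001). By Carathéodory's theorem, the restriction of $\nu_j$ can be replaced by a positive measure with $O(\ell^{d+1})$ atoms and the same moments up to degree $\lfloor\ell\rfloor$. Rescale the box to a unit cube and expand the kernel about its center. For multi-indices $\beta$, we have $\|\partial^\beta\phi_{1/\sqrt2}\|_1\le2^{|\beta|/2}\sqrt{\beta!}$. The $L_1$ error is therefore at most twice the mass of the box times $\sum_{|\beta|>\lfloor\ell\rfloor}(\beta!)^{-1/2}$, which is negligible. Normalizing the resulting finite mixture gives $q$. ∎

### S3 Proof of Proposition 1

Rank the weights in decreasing order. The corresponding atoms remain i.i.d. and independent of the weights. Call an atom *narrow* if $\lambda_{\min}(\Sigma)<\omega^{-2}$, and *wide* otherwise. An atom is narrow with probability $\eta\le A\exp(-\omega^\kappa/A)$.

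Put $K_0=\lceil\omega^d\ell^{c+1}\rceil$. Let $\Omega_n$ be the event that:

1. at most $K_0$ of the first $n^8$ atoms are narrow;
2. all of the first $n^8$ atoms have $\lambda_{\min}(\Sigma)\ge n^{-4/\kappa}$;
3. the total weight $S$ of the narrow atoms after the first $n^8$ is at most $n^{-6}$.

The first condition fails with probability at most $(n^8\eta)^{K_0}\le\exp\{-K_0\omega^\kappa/(2A)\}$. The second fails with probability at most $An^8e^{-n^2/A}$.

For the third, the weights involved are at most $n^{-8}$. Conditionally on the weights, $\mathbb Ee^{n^8S}\le\exp(2\eta n^8)\le e$. The third condition thus fails with probability at most $e^{1-n^2}$. Together these bounds give the claim about $\Pi(\Omega_n^c)$.

The pair $(D_P,N_P)$ is linear in $P$. On $\mathcal X$, it depends only on the restriction of $p_P$ to the box $\mathcal X\times[-\ell,\ell]$. We cover the contributions of the two kinds of atoms separately.

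*Narrow atoms.* Those after the first $n^8$ can be dropped at an $L_1$ cost of $O(\ell n^{-6})$. An atom with $\|\Sigma\|>n^{14}$ gives the box mass $O(\ell n^{-7})$. An atom with $\|\Sigma\|\le n^{14}$ and $|\mu|>n^{14}$ gives it negligible mass. These atoms can be dropped too.

At most $K_0$ atoms remain, and their parameters and inverse covariances are bounded by a power of $n$. Rounding their parameters and weights gives a net of radius $O(\ell n^{-6})$ with $\exp(CK_0\ell)$ elements.

*Wide atoms.* A wide normal distribution is the convolution of another distribution with $\mathrm N(0,\omega^{-2}I_d)$ in the $x$-coordinates. The total contribution of the wide atoms to either $D_P$ or $N_P$ therefore has the form $\phi_{1/\omega}*\nu$. Here $\nu$ is a signed measure of total variation at most $\ell$. Consequently,

$$\|\partial^\beta(\phi_{1/\omega}*\nu)\|_\infty\le\ell\,\omega^d\,(C\omega)^{|\beta|}\sqrt{\beta!}.$$

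On each of $O(\omega^d)$ cubes of side $1/\omega$ covering $\mathcal X$, the Taylor polynomial of degree $\lfloor\ell\rfloor$ has negligible error. In the rescaled variable, its $O(\ell^d)$ coefficients are bounded by a power of $n$. Rounding them gives an $n^{-6}$-net with $\exp(C\omega^d\ell^{d+1})$ elements.

Adding the two nets proves the proposition. After doubling the radius, which remains below $n^{-5}$, we may take the centers in the set being covered. ∎

### S4 Proofs of Theorem 1 and Theorem 3(i)

Apply Lemma 1 with $\epsilon=\epsilon_n$, and let $q_1,\dots,q_K>0$ be the weights of $q$. Then $K\le n$ and $\chi^2(p_0,\bar p)\lesssim\ell^2\epsilon_n^2$.

Require each $V_k$, $k\le K$, to be within $n^{-7}$ of $q_k/(1-\sum_{l<k}q_l)$. This event has probability at least $n^{-CK}$. On it, $\sum_{k\le K}|\pi_k-q_k|\le K^2n^{-7}\le n^{-5}$, and the remaining weight is at most $n^{-5}$.

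Require also that the $k$th atom be within $n^{-C_2}$ of the parameters of the $k$th component of $q$. For large $C_2$, the two normal densities are then within $n^{-5}$ in $L_1$. By (G2), this event has probability at least $\exp(-\ell^C\sigma_k^{-\kappa})$.

On the intersection of these events, $\|p_P-\bar p\|_1\le2n^{-4}$. If $r=\infty$ or $\kappa=0$, the intersection has probability at least

$$\exp\big(-\ell^C\epsilon_n^{-(d+\kappa)/\alpha}\big)=\exp(-\ell^Cn\epsilon_n^2).$$

The hypotheses of Lemma S1 therefore hold, uniformly over the class, with

$$\delta=\epsilon_n\ell^{c_1}\tag{S3}$$

for some constant $c_1$. Lemma S1(b) and (S2) complete the proofs. ∎

### S5 Proofs of Theorem 2 and Theorem 3(ii)–(iii)

**The true functions.** Fix a nonzero smooth $\psi$, supported in the interior of $\mathcal X$, with $|\psi|\le1$ and $\int\psi=0$. For signs $\theta_{jk}\in\{-1,1\}$, put

$$\Psi_j(x)=\sum_{k\in\{0,\dots,2^j-1\}^d}\theta_{jk}\,\psi(2^jx-k),\qquad a_j=c_0\,j^{-2}2^{-j\alpha}.$$

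We use either $v=\sum_{j\ge1}a_j\Psi_j$ or a single term $v=a_j\Psi_j$. In both cases the $\alpha$-Hölder norm of $v$ is $O(c_0)$.

For regression, take $u_0=0$ and $f_0=v$, and write $F_P=f_P$. For density estimation, take $p_0=\phi+v$, and write $F_P=p_P-\phi$. For small $c_0$, the functions $v$ and $\log(1+v/\phi)$ belong to $\mathfrak C^{\alpha,B}$.

In both problems it suffices to bound the distance to $v$ from below in $L_1(\mathcal X)$. All norms and inner products in this section are on $\mathcal X$.

**A bounded version of $F_P$.** Let $b_0=\frac14\min_{\mathcal X}\phi$, and define

$$g_P=\frac{N_P}{\max(D_P,b_0)}\quad\text{(regression)},\qquad g_P=\min(p_P,1)-\phi\quad\text{(density)}.$$

Then $|g_P|\le\ell$. With $H=H(p_P,p_0)$, we claim that

$$\|F_P-g_P\|_1\lesssim\ell H^2,\qquad\|g_P-v\|_2\lesssim\ell H+n^{-4}.\tag{S4}$$

In regression, $D_0\ge2b_0$ on $\mathcal X$ and $|\sqrt{D_P}-\sqrt{D_0}|\le H_x$. The set $\{D_P<b_0\}$ thus has measure $O(H^2)$. Outside it $g_P=f_P$, and (S2) gives the claim. In density estimation, $p_0\le0.6$ for small $c_0$. The claim then follows from

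$$(p_P-1)_+\lesssim(\sqrt{p_P}-\sqrt{p_0})^2,\qquad|\min(p_P,1)-p_0|\le2|\sqrt{p_P}-\sqrt{p_0}|.$$

Apply Proposition 1 with $c=2c_1+1$, where $c_1$ is from (S3). Since $|N_P|\le\ell D_P$, the map $(D_P,N_P)\mapsto g_P$ is $O(\ell)$-Lipschitz in $L_1$. So $\{g_P:P\in\Omega_n\}$ has an $n^{-4}$-net $\mathcal C_n$ in $L_1$, consisting of functions bounded by $\ell$. The net does not depend on the signs, and $\log|\mathcal C_n|\le\omega^d\ell^{C_3}$ for some $C_3\ge1$.

Let $j=j(n)$ be the least integer with $2^{jd}\ge\omega^d\ell^{C_3+5}$. Then

$$\epsilon_n\ell^{-C}\le a_j\le\epsilon_n .$$

**A fixed truth.** Take $v=\sum_ia_i\Psi_i$ with independent uniform signs. Fix a function $g$, and condition on the signs at all levels other than $j$.

On each of the $2^{jd}$ cubes at level $j$, at least one of the two signs puts $v$ at $L_1$ distance $a_j2^{-jd}\|\psi\|_1$ or more from $g$. Hoeffding's inequality gives

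$$\Pr\big(\|g-v\|_1<a_j\|\psi\|_1/4\big)\le\exp(-2^{jd}/8).\tag{S5}$$

The sum of this bound over $g\in\mathcal C_n$ and over $n$ is finite. By the Borel–Cantelli lemma, for almost every choice of signs,

$$\min_{g\in\mathcal C_n}\|g-v\|_1\ge a_j\|\psi\|_1/4\quad\text{for all large }n.$$

Fix such a choice, and take $\delta$ from (S3) with $r=\infty$. Since $n\epsilon_n^2=\omega^{d+\kappa}$, we have $\Pi(\Omega_n^c)\le e^{-5n\delta^2}$. By Lemma S1, the posterior concentrates on $\Omega_n\cap\{H\le\ell\delta\}$. On this set, (S4) gives

$$\|F_P-v\|_1\ge a_j\|\psi\|_1/4-n^{-4}-C\ell^3\delta^2\gtrsim a_j .$$

This proves Theorem 2(i) and (2).

**The posterior mean.** Now take $v=a_j\Psi_j$. For each $g$, the coefficients of the signs in $\langle g,\Psi_j\rangle$ have sum of squares at most $2^{-jd}\|g\|_2^2$. By Hoeffding's inequality and a union bound, the signs can be chosen so that

$$\langle g,\Psi_j\rangle\le\|g\|_2\big\{2^{1-jd}\log(2|\mathcal C_n|)\big\}^{1/2}\lesssim\ell^{-5/2}\|g\|_2\quad\text{for all }g\in\mathcal C_n .\tag{S6}$$

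For this truth, let $\bar p$ be the standard normal density. Then $\chi^2(p_0,\bar p)\lesssim a_j^2$. Require $\pi_1>1-n^{-5}$, and require the first atom to be within $n^{-5}$ of $(0,I)$. This shows that

$$\Pi(\|p_P-\bar p\|_1\le2n^{-4})\ge n^{-C}.$$

Lemma S1 therefore applies with $\delta=Ca_j$. With probability tending to one, the set $\Omega_n\cap\{H\le\ell\delta\}$ has posterior probability at least $1-2e^{-n\delta^2}$.

For $P$ in this set, (S4) gives $\|g_P\|_2\lesssim\ell^2a_j$. The nearest element of $\mathcal C_n$ is within $\sqrt{2\ell}\,n^{-2}$ of $g_P$ in $L_2$, so it obeys the same bound. By (S4) and (S6),

$$\langle F_P,\Psi_j\rangle\lesssim\ell^{-1/2}a_j+n^{-4}+\ell^3a_j^2=o(a_j).$$

For every $P$, we have $|\langle F_P,\Psi_j\rangle|\le\ell$. The posterior mean $\hat F$ of $F_P$ thus also satisfies $\langle\hat F,\Psi_j\rangle\le o(a_j)$. On the other hand, $\langle v,\Psi_j\rangle=a_j\|\psi\|_2^2$ and $|\Psi_j|\le1$. Hence $\|\hat F-v\|_1\gtrsim a_j$. This proves Theorem 2(ii) and the second statement of Theorem 3(ii).

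**General weights.** In density estimation, Proposition 1 gives a net for $p_P-\phi$ itself, whatever the weights. By (S5) and a union bound, some single-level $v=a_j\Psi_j$ is at $L_1$ distance at least $a_j\|\psi\|_1/4$ from all its elements.

The assumption on $\pi_1$ gives the same prior mass bound near the standard normal density as above. Lemma S1(a), with $\delta=Ca_j$, shows that $\Pi(\Omega_n\mid\mathcal D_n)\to1$ in probability. This proves Theorem 3(iii). ∎

### S6 Proof of Theorem 4

With $\psi$ as in Section S5, put

$$h=(n\ell^{2d+1})^{-1/(2\alpha'+d)},\qquad a=c_0h^{\alpha-d/r},\qquad p_0=\phi+a\psi(\cdot/h).$$

We first check that $u_0=\log(p_0/\phi)$ belongs to the class. For cubes of side $2^{-i}$,

$$e(u_0,Q)\lesssim a\min\{1,(2^ih)^{-\lfloor\alpha\rfloor-1}\}.$$

At most $C\max\{1,(2^ih)^d\}$ of these errors are nonzero. Considering $2^ih\le1$ and $2^ih>1$ separately gives (1) for small $c_0$.

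Next, $\chi^2(p_0,\phi)\lesssim a^2h^d\lesssim h^{2\alpha'}$. The prior gives mass at least $n^{-C}$ to $\{\|p_P-\phi\|_1\le2n^{-4}\}$. Lemma S1(a) therefore applies with $\delta=Ch^{\alpha'}$. Put $K=\lceil6n\delta^2\rceil$, so that $K\lesssim h^{-d}\ell^{-2d-1}$.

**Small bandwidths are excluded.** Suppose that $\sigma\le h\ell$ and $\sum_{k>K}\pi_k\le n^{-2}$. Then $p_P$ gives mass at least $0.9$ to a union of $4^dK$ cells of the grid of mesh $h\ell^2$. Any such union has volume $O(1/\ell)$.

Let $T_n=1$ if some $4^dK$ cells contain at least half of the sample. For these $P$, Hoeffding's inequality gives $\mathbb E_P(1-T_n)\le e^{-cn}$. Under $p_0$, all observations lie in $[-n,n]^d$ with probability tending to one. There are at most $e^{CK\ell}$ choices of cells meeting this cube, and $K\ell=o(n)$. Since $p_0$ is bounded,

$$\mathbb E_0T_n\le o(1)+e^{CK\ell}\,2^n(C/\ell)^{n/2}\to0 .$$

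By (S1) and Lemma S1(a), $\Pi^{\mathrm{com}}(\sigma>h\ell\mid\mathcal D_n)\to1$ in probability.

**Large bandwidths miss the bump.** Choose a real Schwartz function $\rho$ whose Fourier transform vanishes on the Euclidean unit ball and which satisfies $\int\rho\psi=1$. This is possible because the Fourier transform of $\psi$ is entire and nonzero.

If $\sigma>h\ell$, Fourier inversion gives $|\int p_P(x)\rho(x/h)\,dx|\lesssim e^{-\ell^2/2}$. The same bound holds with $\phi$ in place of $p_P$. Therefore

$$\int(p_0-p_P)(x)\,\rho(x/h)\,dx\ge ah^d/2 .$$

Pointwise, $|p_P-p_0|\le2\sqrt{p_0}\,|\sqrt{p_P}-\sqrt{p_0}|+(\sqrt{p_P}-\sqrt{p_0})^2$. The left side of the last display is thus at most $C(h^{d/2}H+H^2)$, where $H=H(p_P,p_0)$. Since $a\le1$, this forces $H\gtrsim ah^{d/2}=c_0h^{\alpha'}$. ∎
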